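\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1.1in]{geometry}

\renewcommand{\thesubsection}{\arabic{section}\alph{subsection}}
\renewcommand{\subsection}[1]{\par\medskip\noindent\refstepcounter{subsection}{\bf (\thesubsection) #1.}}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ev}{\mathit{ev}}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
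\newtheorem{corollary}[lemma]{Corollary}

\begin{document}

\title{\bf Monotone symplectic structures\\ are not determined by their deformation class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
In each even dimension from $44$ on, we construct a closed simply-connected manifold with infinitely many monotone symplectic forms which are cohomologous and joined by paths of symplectic forms, but pairwise not symplectomorphic.
\end{abstract}

\section*{Introduction}

{\bf Motivation.}
Call two symplectic forms deformation equivalent if some path of symplectic forms joins them. By Moser's theorem, they are symplectomorphic if the cohomology class stays constant along the path. McDuff \cite{mcduff87} discovered that it is not enough for the class to return to its initial value. Seidel \cite{seidel14} then found a simply-connected instance of this, a pair of $28$-dimensional manifolds distinguished through their Fukaya categories.

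Both constructions use small blowups, whose symplectic class has no preferred status within the deformation class. There is one situation in which a preferred class exists. A form is {\em monotone} if $[\omega] = c_1 \in H^2(X;\bR)$, as for the anticanonical K\"ahler forms on a Fano manifold. Since $c_1$ is a deformation invariant, deformation equivalent monotone forms are automatically cohomologous, and one can ask:
\begin{quote}\it
On a closed simply-connected manifold, are deformation equivalent monotone forms necessarily symplectomorphic?
\end{quote}
The closest earlier result known to us is due to Smith and Ward \cite{smith-ward}. They find infinitely many deformation equivalent, non-isotopic monotone forms on the product of $S^2$ and a cubic threefold. Those forms are pullbacks of each other by diffeomorphisms, so they define a single symplectic manifold.

{\bf The examples.}
We give a negative answer, and at the same time replace Seidel's pair by an infinite family.
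\begin{quote}\it
For each $n \geq 22$, there is a closed simply-connected $2n$-manifold which carries infinitely many monotone symplectic forms, all cohomologous and deformation equivalent, no two of which are symplectomorphic.
\end{quote}
The dimension is larger than in \cite{seidel14}, and we do not expect it to be optimal. We also do not know whether such a family can contain the K\"ahler form of a Fano manifold.

As in \cite{seidel14}, we blow up along a twisted product, whose monodromy becomes trivial after deforming the symplectic form. In our case the fibre is a del Pezzo surface of degree four, for which that behaviour was found in \cite{seidel08}. The new difficulty is that monotonicity dictates the size of the blowup, so it can no longer be taken to be small. To make room for it, we first construct a simply-connected monotone $28$-manifold $Y$ containing a symplectic divisor $E$ with $b_1(E)>0$, whose standard tubular neighbourhood is as large as we like. It is the resolution of a quotient of $SO^0(8,2)/(U(4) \times SO(2))$. Monotone forms on homogeneous spaces of this kind go back to Reznikov \cite{reznikov} and Fine--Panov \cite{fine-panov}; see also \cite{dellavedova-gatti}. The strategy of killing the fundamental group by resolving an orbifold quotient is that used in \cite{fine-panov} for Calabi--Yau manifolds. By working in real rank two, we can use Margulis' normal subgroup theorem to keep the singular loci far apart while still killing the whole group. Our examples are blowups of $Y \times F$, where $F$ is Fano, along bundles of del Pezzo surfaces over $E$.

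{\bf The invariant.}
In a monotone manifold, holomorphic spheres of Chern number one form compact moduli spaces, well-defined up to bordism. McDuff extracted Hopf invariants from such spaces, and Smith and Ward recast these as cohomology classes on spaces of maps. Such classes depend on choices of primitives, which a diffeomorphism can change. We combine six of them, on two different moduli spaces, so that this dependence cancels. Algebraically, the combination is modelled on the Bianchi--Massey tensor of \cite{crowley-nordstrom}. It can be viewed as a quantum Massey product; for the use of such products to detect monodromy, see \cite{blaier}. Neither Floer theory nor virtual techniques are needed.

{\bf Structure of the paper.}
Section \ref{sec:invariant} defines the invariant and carries out the basic computation for a loop of del Pezzo surfaces. Section \ref{sec:base} constructs $Y$. The examples, and the deformations connecting them, are built in Section \ref{sec:twist}. Section \ref{sec:distinguish} tells them apart.

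\section{Families of spheres\label{sec:invariant}}

Cohomology has real coefficients unless otherwise stated. We often omit pullbacks from the notation.

\subsection{A secondary class}
Consider the quadratic forms in four variables
\begin{equation}
\begin{aligned}
(q_1,\dots,q_6) & = (u_1^2-u_2^2,\; u_3^2-u_4^2,\; u_1u_3,\; u_2u_4,\; u_1u_4,\; u_2u_3), \\
(q_1^*,\dots,q_6^*) & = (q_2,\; q_1,\; -2q_3,\; -2q_4,\; 2q_5,\; 2q_6).
\end{aligned}
\end{equation}
Write $q_i(\cdot,\cdot)$ for the symmetric bilinear form with $q_i(u,u) = q_i(u)$. With $[ij] = u_iv_j-u_jv_i$, we have
\begin{equation} \label{eq:b}
B(u,v) := \sum_i q_i(u)\, q_i^*(v) = [13]^2 + [24]^2 - [14]^2 - [23]^2.
\end{equation}

\begin{definition}
A {\em frame} of even degree $d$ on a manifold $X$ is a quadruple $a = (a_1,\dots,a_4)$ of classes in $H^d(X)$ such that $q_i(a) = 0$ for all $i$. A {\em lift} of the frame consists of closed forms $\hat{a}_j$ representing the $a_j$, together with forms $\eta_i$ satisfying $d\eta_i = q_i(\hat{a})$.
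\end{definition}

A family of spheres in $X$ is an oriented $S^2$-bundle $p: \cU \to \cM$ with a smooth map $\ev: \cU \to X$. It induces a map $\mu = p_*\ev^*: H^*(X) \to H^{*-2}(\cM)$. Fix a frame and a lift. Choose a closed two-form $\epsilon$ on $\cU$ representing half the vertical Euler class. By Leray--Hirsch, there are closed forms $\mu_j,\nu_j$ on $\cM$ and forms $c_j$ on $\cU$ such that
\begin{equation} \label{eq:decompose}
\ev^*\hat{a}_j = \tilde{a}_j + dc_j, \qquad \tilde{a}_j = \epsilon \wedge \mu_j + \nu_j.
\end{equation}
Here $[\mu_j] = \mu(a_j)$. Writing $\vec\mu$, $\vec\nu$ for the quadruples of these forms, set
\begin{equation} \label{eq:theta}
\beta_i = p_*\big(\ev^*\eta_i - q_i(c,\, \tilde{a} + \ev^*\hat{a})\big), \qquad
\Theta = \sum_i \beta_i \wedge q_i^*(\vec\mu).
\end{equation}

\begin{lemma} \label{th:theta}
$\Theta$ is closed. Its class in $H^{4d-7}(\cM)$ depends only on the lift and the family, and commutes with pullback of families. For any two lifts of $a$, there are $z_i \in H^{2d-1}(X)$ such that the resulting classes differ, on every family, by $\sum_i \mu(z_i)\, q_i^*(\mu(a))$.
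\end{lemma}

\begin{proof}
The form whose fibre integral is $\beta_i$ has differential $q_i(\tilde{a})$. Hence
\[
d\beta_i = q_i(\vec\mu) \wedge p_*(\epsilon^2) + 2q_i(\vec\mu,\vec\nu).
\]
By \eqref{eq:b}, $B(u+sv,u) = s^2B(v,u)$. The vanishing of the terms of order $0$ and $1$ in $s$ gives $d\Theta = 0$.

By Leray--Hirsch again, two decompositions \eqref{eq:decompose} with the same $\epsilon$ are related by substitutions
\[
(\mu_j,\nu_j,c_j) \longmapsto (\mu_j + db,\; \nu_j + db',\; c_j - \epsilon \wedge b - b' + db''),
\]
with $b,b'$ forms on $\cM$ and $b''$ a form on $\cU$. A change $\epsilon \mapsto \epsilon + d\lambda$ can be compensated by $c_j \mapsto c_j - \lambda \wedge \mu_j$. After multiplying $b,b',b'',\lambda$ by the coordinate $s \in [0,1]$, the same formulae define a choice over $\cM \times [0,1]$ which interpolates between the two given ones. So $[\Theta]$ is independent of the choices, and it is then clearly natural.

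In the same way, the lift $(\hat{a} + d(sb),\, \eta_i + q_i(sb,2\hat{a}+d(sb)))$ on $X \times [0,1]$ allows one to change $\hat{a}$ by any quadruple of exact forms without changing $[\Theta]$. Two lifts with the same $\hat{a}$ differ by adding closed forms to the $\eta_i$, and their classes are the $z_i$.
\end{proof}

\subsection{Monotone manifolds}
Let $(X,\omega)$ be closed and monotone, and $A \in H_2(X;\bZ)$ a class with $c_1(A) = 1$. This has the least possible positive area, so spheres in class $A$ are simple and cannot bubble. For generic tame $J$, the unparametrized $J$-holomorphic spheres in class $A$ therefore form a closed oriented manifold $\cM_A$, carrying a family of spheres. Different generic choices of $J$ give bordant families \cite[Chapters 3 and 5]{mcduff-salamon}.

A {\em marking} $\mathfrak{d} = (a,b,b',A,A')$ of $X$ consists of a frame $a$ of degree $4$, classes $b \in H^6(X)$ and $b' \in H^4(X)$, and two homology classes $A,A'$ of Chern number one. Given a lift of $a$ and a class $\zeta \in H^*(X;\bZ)$, put
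\begin{equation} \label{eq:integral}
\cI(\zeta) = \int_{\cM_A} \Theta\, \mu(b)\, \mu(\zeta) + \int_{\cM_{A'}} \Theta\, \mu(b')^2\, \mu(\zeta).
\end{equation}
By Lemma \ref{th:theta} and Stokes' theorem, this is independent of $J$.

\begin{definition} \label{th:phi}
We call $\zeta$ {\em unambiguous} if $\cI(\zeta)$ is the same for all lifts of $a$. Let $\Phi(X,\omega,\mathfrak{d}) \subset \bR$ be the subgroup formed by the values of $\cI$ on unambiguous integral classes.
\end{definition}

A symplectomorphism carries markings to markings, and preserves the associated groups.

\subsection{A loop of del Pezzo surfaces\label{subsec:dp}}
Let $\Delta = \{|z| \leq 1/2\} \subset \bC$. For $z \in \Delta$, let $S_z$ be the blowup of $\bP^1 \times \bP^1$, with coordinates $(s,w)$, at the four points
\begin{equation}
(0,0), \quad (1,1), \quad (\infty,\infty), \quad (2,z).
\end{equation}
These form a smooth family $\cS \to \Delta$, diffeomorphic to a product $\Delta \times S$. Denote its restriction to the boundary circle by $\partial\cS$. For $z \neq 0$, no two of the points lie on a ruling and the four do not lie on a $(1,1)$-curve, so $S_z$ is a del Pezzo surface of degree four. In $S_0$, the proper transform $R$ of $\{w = 0\}$ is a $(-2)$-curve.

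Write $\sigma,\phi \in H^2(S)$ for the classes of the fibres of $s$ and $w$, and $e_1,\dots,e_4$ for the exceptional classes. The classes $\gamma_j = 2e_j - \phi$ are mutually orthogonal, are orthogonal to $c_1(S)$, and have square $-4$. In particular, they form a frame of degree $2$ on $\cS$. For a curve $L$, put $\gamma(L) = (\gamma_j \cdot L)_j \in \bZ^4$. The sixteen lines on $S_z$, $z \neq 0$, are listed below, where $1 \leq j \leq 4$, $\mathbf{1}_j$ is the $j$-th unit vector, and $\mathbf{1} = (1,1,1,1)$.
\begin{equation} \label{eq:lines}
\begin{array}{c|cccc}
L & \;e_j\; & \;\phi - e_j\; & \;\sigma - e_j\; & \;\sigma + \phi - \sum_{i \neq j} e_i \\ \hline
\gamma(L) & -2\cdot\mathbf{1}_j & 2\cdot\mathbf{1}_j & 2\cdot\mathbf{1}_j - \mathbf{1} & \mathbf{1} - 2\cdot\mathbf{1}_j \\
\sigma \cdot L & 0 & 1 & 0 & 1
\end{array}
\end{equation}
Each line sweeps out a family of spheres $\cU_L \subset \partial\cS$, parametrized by $\partial\Delta$.

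\begin{lemma} \label{th:balanced}
For each $i$, we have $\sum_L q_i^*(\gamma(L))\, [L] = 0$ in $H^2(S)$.
\end{lemma}

\begin{proof}
For a form $u_i^2-u_j^2$, only the first two columns of \eqref{eq:lines} contribute, giving $4\phi - 4\phi$. For a form $u_iu_j$ with $i \neq j$, only the last two columns contribute. The two lines in those columns with a given index have the same coefficient, and their classes add up to $c_1(S) - \phi$. That coefficient is $-1$ for two of the indices, and $+1$ for the other two.
\end{proof}

\begin{lemma} \label{th:residue}
Take a lift of $\gamma$ defined on the whole of $\cS$, and let $n_L = \int_{\partial\Delta} \Theta$ be the resulting number for the family $\cU_L$. Then each $n_L$ is a multiple of $8$, and $\sum_L n_L = 16$.
\end{lemma}

\begin{proof}
Twelve of the families extend to smooth families of spheres over $\Delta$, so that $n_L = 0$ for them. The others are the proper transforms of
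\begin{equation}
w = 0, \qquad w = z, \qquad 2w = zs, \qquad (2-z)\,w(s-1) = z(s-w).
\end{equation}
Their vectors $\gamma(L)$ are $(2,0,0,0)$, $(0,0,0,2)$, $(1,-1,1,1)$ and $(1,1,-1,1)$. In each case, the total space $\bar\cU \subset \cS$ is a smooth surface, and its fibre over $z = 0$ is the union of $R$ and one other smooth rational curve. For the first two, this is because exactly one of the four blown up sections crosses the surface, and does so transversally. For the last two, it can be read off from the equations. Thus $\bar\cU$ is the blowup of $\Delta \times \bP^1$ at an interior point, with exceptional curve $R$.

Let $\epsilon$ be the pullback of a unit area form on $\bP^1$, and $\epsilon_R$ a closed form supported near $R$ and Poincar\'e dual to it. On $\bar\cU$ we can write
\[
\hat\gamma_j = \tilde\gamma_j + dc_j, \qquad \tilde\gamma_j = (\gamma_j \cdot L)\,\epsilon - (\gamma_j \cdot R)\,\epsilon_R.
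\]
On the boundary, this is a decomposition as in \eqref{eq:decompose}, with $\vec\mu = \gamma(L)$ constant. Since $\epsilon^2 = 0$, $\int \epsilon \wedge \epsilon_R = 0$ and $\int \epsilon_R^2 = -1$, Stokes' theorem gives
\[
\int_{\partial\Delta} \beta_i = \int_{\bar\cU} q_i(\tilde\gamma) = -q_i(\gamma(R)).
\]
Now $[R] = \phi - e_1 - e_4$, so $\gamma(R) = (2,0,0,2)$. With $v = \gamma(L)$, we get
\[
n_L = -B(\gamma(R),v) = 4(v_1-v_4)^2 - 4v_2^2 - 4v_3^2.
\]
The four values are $16$, $16$, $-8$ and $-8$.
\end{proof}

\section{An arithmetic construction\label{sec:base}}

We write $S^1 = \bR/\bZ$, and let it act on $(\bC,\omega_\bC)$ by rotation, with Hamiltonian $\pi|t|^2$. This section is devoted to the following result.

\begin{proposition} \label{th:base}
For every $T>0$ there is a closed simply-connected monotone $28$-manifold $(Y,\omega_Y)$, containing a connected symplectic submanifold $(E,\omega_E)$ of real codimension two, with the following properties.
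\begin{itemize}
\item[(i)] $b_1(E) > 0$.
\item[(ii)] There is a principal circle bundle $\cP \to E$ with connection form $\theta$, such that $\omega_E + h\, d\theta$ is symplectic for all $h \geq 0$.
\item[(iii)] A neighbourhood of $E$ is isomorphic to $\cP \times_{S^1} \{|t| \leq T\}$, with the form $\omega_E + \omega_\bC + d(\pi|t|^2\theta)$.
\end{itemize}
\end{proposition}

\subsection{An adjoint orbit}
Equip $\bR^{10}$ with a quadratic form of signature $(8,2)$, and orient its maximal positive subspaces continuously. Let $G \subset O(8,2)$ be the subgroup preserving those orientations. It has two components. The one other than $G^0 = SO^0(8,2)$ contains the reflections $\iota_v$ in negative vectors $v$, while reflections in positive vectors do not belong to $G$.

Let $\cZ \subset \mathfrak{so}(8,2)$ be the set of skew endomorphisms $I$ whose kernel $\Pi$ is a negative definite plane, and which restrict to a positively oriented complex structure on $\Pi^\perp$. This is an adjoint orbit,
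\begin{equation}
\cZ = G/(U(4) \times O(2)).
\end{equation}
It fibres over the symmetric space $\cD$ of negative planes, with fibre $SO(8)/U(4)$. Hence it is simply-connected, of dimension $16+12 = 28$. Let $V \to \cZ$ be the Hermitian bundle with fibres $(\Pi^\perp,I)$, and $\omega_\cZ$ the first Chern form of the canonical invariant connection on $\det V$. Up to a nonzero constant, this is the Kirillov--Kostant form $\mathrm{tr}(I[\cdot,\cdot])$, so it is symplectic.

\begin{lemma} \label{th:orbit}
For a suitable invariant compatible almost complex structure, there is a $G$-equivariant isomorphism $\det T\cZ \cong \det V$.
\end{lemma}

\begin{proof}
The tangent space at $I$ is $\Lambda^2_\bC V \oplus (V \otimes_\bR \Pi)$, where the first summand is tangent to the fibre of $\cZ \to \cD$. On the two summands, $\mathrm{ad}_I$ acts as $2i$ and $i$, respectively. The trace form is negative definite on the first, and positive definite on the second. Therefore, either $\Lambda^2 V \oplus (\bar{V} \otimes \Pi)$ or its conjugate is a compatible complex structure. In the second case, the fibre would have $c_1 = -3[\omega_\cZ]$, which is impossible for a coadjoint orbit of a compact group. So $\det T\cZ = (\det V)^3 \otimes (\det V)^{-2} \otimes (\det \Pi)^4 \cong \det V$.
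\end{proof}

\subsection{Fixed loci of reflections}
Let $v$ be a negative vector. The fixed locus of $\iota_v$ in $\cD$ is the set $\cD_v$ of planes containing $v$, a totally geodesic hyperbolic $8$-space. Its fixed locus in $\cZ$ is the whole preimage $\cZ_v$ of $\cD_v$, a symplectic submanifold of real codimension $8$. Let $G_v = SO^0(v^\perp) \cong SO^0(8,1)$, and let $\cP_v \to \cZ_v$ be the unit sphere bundle of the normal bundle, with its Hopf circle action.

\begin{lemma} \label{th:tube}
There is a $G_v$-equivariant diffeomorphism $\cZ \setminus \cZ_v \cong \cP_v \times (0,\infty)$ under which
\begin{equation} \label{eq:tube}
\omega_\cZ = \omega_\cZ|\cZ_v + d(\rho\,\theta_v).
\end{equation}
Here $\theta_v$ is an invariant connection form for the Hopf action, and the coordinate $\rho \in (0,\infty)$ is an increasing function of the distance to $\cD_v$. The reflection $\iota_v$ acts by a half turn of the Hopf circles.
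\end{lemma}

\begin{proof}
Normalize $v$, and fix $I \in \cZ_v = G_v/U(4)$. For a unit vector $u \in \Pi^\perp$ and $l \geq 0$, let $I_{u,l}$ be the conjugate of $I$ by the boost taking $u$ to $\cosh(l)u + \sinh(l)v$. These points form a submanifold $\cC \cong \bR^8$. The normal exponential map of $\cD_v \subset \cD$ is a diffeomorphism, and it lifts to an identification $\cZ = G_v \times_{U(4)} \cC$.

Up to a constant, the moment map $\Psi$ of the $G_v$-action is the projection to $\mathfrak{so}(v^\perp)$. It sends $I_{u,l}$ to
\begin{equation} \label{eq:moment}
I + (\cosh(l) - 1)\, I_u \in \mathfrak{u}(4),
\end{equation}
where $I_u$ agrees with $I$ on the span of $u$ and $Iu$, and vanishes on its orthogonal complement. The restriction of $\omega_\cZ$ to $\cC$ is closed and $U(4)$-invariant. Hence it equals $d(\rho\,\theta_{S^7})$, where $\theta_{S^7}$ is the standard Hopf connection and $\rho$ is a function of $l$ vanishing at $l = 0$. This function is the Hamiltonian of the centre of $U(4)$, so by \eqref{eq:moment} it is a nonzero multiple of $\cosh(l)-1$. The multiple is positive when the Hopf circles are oriented by the symplectic structure of the normal bundle.

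With $\vartheta$ the Maurer--Cartan form, the pullback of $\omega_\cZ$ to $G_v \times \cC$ is $\omega_\cZ|\cC + d\langle \Psi, \vartheta \rangle$. By \eqref{eq:moment}, $\Psi(I_{u,l}) = \Psi(I) + \rho\,\Psi_1(u)$ for some $\Psi_1$ independent of $l$. This gives \eqref{eq:tube}, with $\theta_v = \theta_{S^7} + \langle \Psi_1,\vartheta \rangle$. Finally, $\iota_v$ commutes with $G_v$ and takes $I_{u,l}$ to $I_{-u,l}$.
\end{proof}

\subsection{The lattice}
Now take the quadratic form to be
\begin{equation}
x_1^2 + \cdots + x_8^2 - \sqrt{2}\,(x_9^2 + x_{10}^2).
\end{equation}
Its Galois conjugate is definite, so its group $\Lambda$ of isometries over $\bZ[\sqrt{2}]$ is a cocompact lattice in $O(8,2)$. Let $\Lambda(m)$ be the subgroup of those elements of $\Lambda \cap G^0$ which are congruent to the identity modulo $m$. It is normal of finite index, and for $m \geq 3$ it is torsion-free and has no element with eigenvalue $-1$. Let $v_0$ be the last basis vector, so that $\iota_{v_0} \in \Lambda$. We use two results.

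\begin{theorem}[Margulis \cite{margulis}] \label{th:margulis}
A normal subgroup of a lattice in a connected simple Lie group with finite centre and real rank at least two is either finite or of finite index.
\end{theorem}

\begin{theorem}[Millson \cite{millson}] \label{th:millson}
The isometry group over $\bZ[\sqrt{2}]$ of $x_1^2 + \cdots + x_8^2 - \sqrt{2}\,x_9^2$ has a congruence subgroup with positive first Betti number.
\end{theorem}

\begin{lemma} \label{th:lattice}
For any $l>0$, there is a cocompact lattice $\Gamma \subset G$ containing $\iota_{v_0}$, such that:
\begin{itemize}
\item[(i)] each nontrivial torsion element is a reflection in a negative vector, and these reflections generate $\Gamma$;
\item[(ii)] the fixed loci in $\cD$ of distinct reflections of $\Gamma$ are at distance greater than $l$;
\item[(iii)] if $\iota_v \in \Gamma$, the stabilizer of $\cD_v$ in $\Gamma$ is $\Gamma_v \times \langle \iota_v \rangle$ for some torsion-free $\Gamma_v \subset G_v$; and $b_1(\Gamma_{v_0}) > 0$.
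\end{itemize}
\end{lemma}

\begin{proof}
Take $m > 18$ divisible by the level in Theorem \ref{th:millson}, and put $\Lambda' = \Lambda(m) \rtimes \langle \iota_{v_0} \rangle$. A nontrivial torsion element of $\Lambda'$ is congruent to $\iota_{v_0}$, hence is an involution. Its trace is an integer in $[-10,10]$ congruent to $8$ modulo $m$, so it is a reflection. As it belongs to $G$, it is the reflection in a negative vector.

Let $\Gamma$ be the subgroup generated by all the reflections in $\Lambda'$. Then $\Gamma \cap \Lambda(m)$ is normal in $\Lambda(m)$. It contains $\iota_{v_0}\iota_{gv_0}$ for all $g \in \Lambda(m)$, and so is infinite, because the orbit of the line $\bR v_0$ is infinite by Borel density. By Theorem \ref{th:margulis}, $\Gamma$ has finite index in $\Lambda$. This gives (i).

By cocompactness, only finitely many conjugacy classes in $\Lambda$ move some point of $\cD$ by at most $2l$. For large $m$, the normal subgroup $\Lambda(m)$ contains none of them except the identity. The product of two distinct reflections of $\Gamma$ is a nontrivial element of $\Lambda(m)$, and it moves some point by at most twice the distance between their fixed loci. This gives (ii).

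An element of $\Lambda(m)$ preserving $\cD_v$ preserves $\bR v$, hence fixes $v$ and lies in $G_v$. This gives the description of the stabilizer. Finally, $\Gamma_{v_0}$ has finite index in the group from Theorem \ref{th:millson}, and passing to a subgroup of finite index cannot decrease $b_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{th:base}]
The compact symplectic orbifold $\Gamma \backslash \cZ$ is singular along finitely many disjoint submanifolds $\Gamma_v \backslash \cZ_v$, with transverse model $\bC^4/\pm 1$. Consider one of them, and put
\[
\cP = (\Gamma_v \times \langle \iota_v \rangle) \backslash \cP_v, \qquad \theta = 2\theta_v, \qquad h = \rho/2-1.
\]
Then $\theta$ is a connection on the circle bundle $\cP$, whose base $E_v$ is a $\bP^3$-bundle over $\Gamma_v \backslash \cZ_v$. The form \eqref{eq:tube} becomes $\omega_{E_v} + d(h\theta)$, where $\omega_{E_v} = \omega_\cZ|\cZ_v + d\theta$. Since it is symplectic for all $\rho>0$, the reduced forms $\omega_{E_v} + h\,d\theta$ are symplectic for all $h>-1$.

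By Lemma \ref{th:lattice}(ii), we can arrange that the regions $\{h \leq \pi T^2\}$ belonging to the various singular components embed disjointly into $\Gamma \backslash \cZ$. In each of them, perform the symplectic cut \cite{lerman} which removes $\{h<0\}$ and collapses the circles in $\{h = 0\}$. The outcome is a closed symplectic manifold $Y$ with divisors $E_v$. The divisor $E = E_{v_0}$ has fundamental group $\Gamma_{v_0}$, and satisfies (i)--(iii).

The complement of the fixed loci in $\cZ$ is simply-connected, and $\Gamma$ acts freely on it. Hence $\pi_1(Y \setminus \bigcup E_v) = \Gamma$. The meridians of the $E_v$ represent the conjugacy classes of reflections, which generate $\Gamma$. So $Y$ is simply-connected.

By Lemma \ref{th:orbit}, the class $[\omega_Y] - c_1(Y)$ vanishes on $Y \setminus \bigcup E_v$. It is therefore a linear combination of the $[E_v]$. A line in a $\bP^3$-fibre of $E_v$ has area $2$, intersection number $-2$ with $E_v$, and Chern number $4-2 = 2$. It is disjoint from the other divisors. Evaluating on these lines shows that all the coefficients vanish, so $Y$ is monotone.
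\end{proof}

\section{Twisting along a divisor\label{sec:twist}}

\subsection{A Fano manifold}
Fix $N \geq 7$, and put $r = N-1$. We first embed the loop from Section \ref{subsec:dp} into a fixed Fano manifold.

On $S_z$, $z \neq 0$, the classes $\sigma$ and $\xi = c_1(S) - \sigma$ are complementary pencils of conics. Together they present $S_z$ as a double cover of $\bP^1 \times \bP^1$, branched along a smooth curve of bidegree $(2,2)$. Complex vector bundles over a circle are trivial. We can therefore choose bases $(x_0,x_1)$ of the second pencil, and identifications
\begin{equation}
S_z = \{ \upsilon^2 = g_z(s;x_0,x_1) \},
\end{equation}
depending smoothly on $z \in \partial\Delta$. By general position, we may assume that the conics $\{x_0 = 0\}$ and $\{x_1 = 0\}$ are smooth for all such $z$.

Take general forms $P_2,\dots,P_N$ of bidegree $(2,1)$ on $\bP^1 \times \bP^N$. Let $F$ be the double cover of $\bP^1 \times \bP^N$ given by
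\begin{equation}
\upsilon^2 = x_2P_2(s;x) + \cdots + x_NP_N(s;x).
\end{equation}

\begin{lemma} \label{th:embed}
$F$ is smooth. There are linear forms $l_{j,z}(x_0,x_1)$, depending smoothly on $z \in \partial\Delta$, such that $S_z$ is identified with the transverse zero locus in $F$ of
\begin{equation} \label{eq:y}
y = (x_j - l_{j,z}(x_0,x_1))_{2 \leq j \leq N}.
\end{equation}
\end{lemma}

\begin{proof}
Since $r \geq 6$, the restrictions of the $P_j$ to $\{x_2 = \cdots = x_N = 0\} = \bP^1 \times \bP^1$ span the six-dimensional space of forms of bidegree $(2,1)$. In particular, they have no common zero, so the branch divisor is smooth along that locus. It is smooth elsewhere by Bertini's theorem.

Substituting $x_j = l_j(x_0,x_1)$ into $\sum x_jP_j$ defines a map from $r$-tuples of linear forms to forms of bidegree $(2,2)$. It takes $0$ to $0$, and by the spanning property it is a submersion there. Apply a local right inverse to $\varepsilon g_z$, for a small constant $\varepsilon>0$. The resulting zero scheme of $y$ is the smooth surface $S_z$, so it is cut out transversally.
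\end{proof}

Write $\sigma,\xi \in H^2(F)$ also for the pullbacks of the hyperplane classes of $\bP^1$ and $\bP^N$. They restrict to the classes of the same name on $S_z$, and
\begin{equation}
c_1(F) = \sigma + N\xi.
\end{equation}
The branch divisor is ample both in $F$ and in $\bP^1 \times \bP^N$. By the Lefschetz theorem, the covering map induces isomorphisms on $\pi_i$ for $i<N$.

Let $\omega_\sigma,\omega_\xi$ be the pullbacks of the Fubini--Study forms representing $\sigma,\xi$, and $\kappa$ a K\"ahler form on $F$ in the class $\sigma + \xi$. For $M \geq 1$, consider the K\"ahler form
\begin{equation}
\omega_{F,M} = \kappa + r\,\omega_\xi + (M-1)\,\omega_\sigma.
\end{equation}
Its class is $M\sigma + N\xi$, so it is monotone for $M = 1$.

\begin{lemma} \label{th:contract}
For large $M$, the loop $(S_z)_{z \in \partial\Delta}$ extends to a family of symplectic submanifolds of $(F,\omega_{F,M})$ parametrized by $\Delta$.
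\end{lemma}

\begin{proof}
As in \cite[Section 5]{seidel14}, we use Gromov's $h$-principle for isosymplectic immersions of positive codimension, in its parametric form (\cite[3.4.2]{gromov}; see also \cite[12.1.1 and 16.4.3]{eliashberg-mishachev}). The case we need is as follows. Take a disc of maps from a closed simply-connected symplectic manifold to a symplectic manifold of higher dimension, which preserve the symplectic class and are covered by symplectic bundle injections. Suppose that over the boundary, these data are those of isosymplectic immersions. Then the boundary family extends to a disc of isosymplectic immersions.

For all $z \in \Delta$, the class $c_1(S_z)$ is relatively ample for $s: S_z \to \bP^1$. So for large $M$, the class $M\sigma + N\xi = Nc_1(S_z) + (M-N)\sigma$ is K\"ahler on every $S_z$. By convexity, the forms $\omega_{F,M}|S_z$, $z \in \partial\Delta$, extend to a family of K\"ahler forms in this class over $\Delta$. By Moser's theorem, $\cS \to \Delta$ is then a trivial symplectic fibre bundle.

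The map $\partial\cS \to \bP^1 \times \bP^N$ extends to $\cS$. For the first factor, use $s$. For the second, the line bundle with Chern class $\xi$ extends, and its sections $x_0,\dots,x_N$ extend smoothly without common zeros, since $\dim_\bR \cS = 6$. Because $N > 6$, this extension lifts, up to homotopy relative to the boundary, to a map $\cS \to F$. The space of symplectic linear injections $\bC^2 \to \bC^{N+1}$ is $(2N-2)$-connected, so the bundle injections extend as well.

The $h$-principle now gives a disc of symplectic immersions. Since $2 + 2 \cdot 4 < \dim_\bR F$, a small perturbation relative to $\partial\Delta$ makes all of them embeddings, and their images remain symplectic.
\end{proof}

\subsection{Blowing up in families}
Let $\cW \to \partial\Delta$ be the family whose fibre $W_z$ is the complex blowup of $\bC \times F$ along $\{0\} \times S_z$. Rotation of the coordinate $t \in \bC$ induces a circle action on $\cW$, with generator $\partial$.

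The $y$ from \eqref{eq:y} is a section of the bundle $\cN = \mathcal{O}(\xi)^{\oplus r}$ over $\partial\Delta \times F$. Give this its standard metric and connection. Away from the centre of the blowup, we have the invariant one-form
\begin{equation} \label{eq:lambda}
\lambda = \frac{1}{2\pi}\, \frac{\mathrm{Im}\big(\bar{t}\,dt + \langle y, \nabla y \rangle\big)}{|t|^2 + |y|^2},
\end{equation}
where the Hermitian product is antilinear in the first variable. The form $\omega_\xi + d\lambda$ is the pullback of the Fubini--Study form by the map $[tx:y]$ to projective space. That map extends smoothly to $\cW$, is holomorphic on each $W_z$, and restricts to a linear embedding on each exceptional fibre $\bP^r$. The function $\lambda(\partial) = |t|^2/(|t|^2+|y|^2)$ also extends smoothly.

Fix a cutoff function $\chi_0 \geq 0$ which equals $1$ on $[0,1/3]$ and $0$ on $[2/3,\infty)$, and put $\chi = \chi_0(|t|/T)$. On $\cW$, define
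\begin{equation} \label{eq:model}
\Omega_{M,\delta} = \omega_\bC + \omega_{F,M} + \delta\, d(\chi\lambda), \qquad
h_\delta = \pi|t|^2 + \delta\,\chi\,\lambda(\partial).
\end{equation}
For $\delta>0$, these satisfy
\begin{equation} \label{eq:hamiltonian}
d\Omega_{M,\delta} = 0, \qquad \Omega_{M,\delta}(\partial,\cdot) = -dh_\delta, \qquad h_\delta \geq 0.
\end{equation}

\begin{lemma} \label{th:large}
If $T$ is sufficiently large, $\Omega_{M,\delta}$ tames the complex structure of each $W_z$, for all $M \geq 1$ and $0 < \delta \leq r$.
\end{lemma}

\begin{proof}
Where $\chi = 1$, the form is
\[
\omega_\bC + \kappa + (M-1)\,\omega_\sigma + (r-\delta)\,\omega_\xi + \delta\,(\omega_\xi + d\lambda).
\]
Each term is semipositive. The sum of the first two is positive except on vectors tangent to the exceptional fibres, and on those the last term is positive. On the region $|t| \geq T/3$, we have $\lambda = O(T^{-1})$, $d\lambda = O(T^{-2})$ and $d\chi = O(T^{-1})$ in the product metric. So there, $d(\chi\lambda)$ is small compared with $\omega_\bC + \kappa$.
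\end{proof}

From now on, we fix such a $T$.

\begin{lemma} \label{th:small}
For $M$ large and then $\delta$ small, the family $(\cW,\Omega_{M,\delta},h_\delta)$ and its circle action extend over $\Delta$. The extension is fibrewise symplectic, satisfies \eqref{eq:hamiltonian}, and on $\{|t| \geq 2T/3\}$ agrees with the product family with form $\omega_\bC + \omega_{F,M}$ and Hamiltonian $\pi|t|^2$.
\end{lemma}

\begin{proof}
Take the family of submanifolds $\cS' \subset \Delta \times F$ from Lemma \ref{th:contract}. Choose a family of tame almost complex structures on $F$ which preserve these submanifolds, and which equal the integrable one over $\partial\Delta$. Over $\partial\Delta$, $\nabla y$ identifies the complex normal bundle with $\cN$. Using a tubular neighbourhood, we can therefore extend $\cN$, its metric and connection, and $y$ to a neighbourhood of $\cS'$, so that $y$ cuts out $\cS'$ transversally and $\nabla y$ is fibrewise complex linear along $\cS'$. After modifying the almost complex structures near $\cS'$, without changing them along $\cS'$ or over $\partial\Delta$, we may assume that $\nabla y$ is fibrewise complex linear on a smaller neighbourhood.

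Near $\{0\} \times \cS'$, define the blowup of $\Delta \times \bC \times F$ to be the closure of the graph of $[t:y]$ in $\bP(\bC \oplus \cN)$. This extends $\cW$. Each of its fibres over $\Delta$ is an almost complex submanifold, for the almost complex structure on the projective bundle determined by the connection. Formula \eqref{eq:lambda} defines $\lambda$ near the centre, and $d\lambda$ is the restriction of the curvature form of the relative hyperplane bundle. That form is positive on the fibres of the projective bundle. Hence, on a fixed neighbourhood of the exceptional divisor, $\omega_\bC + \omega_{F,M} + \delta\,d\lambda$ is fibrewise taming for all small $\delta>0$.

By an invariant partition of unity, extend $\chi\lambda$ to an invariant one-form $\lambda'$ over $\Delta$. We can arrange that it equals $\lambda$ near the centre, vanishes for $|t| \geq 2T/3$, and satisfies $\lambda'(\partial) \geq 0$. Use $\lambda'$ instead of $\chi\lambda$ in \eqref{eq:model}. Away from the exceptional divisor, the resulting form is a small perturbation of $\omega_\bC + \omega_{F,M}$, so it is fibrewise symplectic everywhere.
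\end{proof}

\subsection{The examples\label{subsec:examples}}
Take $Y$ and $E$ from Proposition \ref{th:base}, for our value of $T$. Choose a smooth map $\tau: E \to S^1$ representing a primitive class $\alpha \in H^1(E;\bZ)$. For $k \geq 0$, put
\begin{equation}
\tau_k = \tfrac12 e^{2\pi i k\tau}: E \longrightarrow \partial\Delta.
\end{equation}
Form the fibre product of $\cP$ and $\cW$ over $\partial\Delta$, using $\tau_k$, and divide by the antidiagonal circle action. The quotient is a bundle over $E$ with fibres $W_z$. By \eqref{eq:hamiltonian}, the closed form
\begin{equation} \label{eq:coupling}
\omega_E + \Omega_{M,\delta} + d(h_\delta\,\theta)
\end{equation}
descends to it.

\begin{lemma} \label{th:coupling}
The form \eqref{eq:coupling} is symplectic, for all $k$, $M \geq 1$ and $0<\delta \leq r$.
\end{lemma}

\begin{proof}
It is symplectic on the fibres. Because the base of $\cW$ is one-dimensional, the kernel of $\Omega_{M,\delta}$ is a line field transverse to the $W_z$. By \eqref{eq:hamiltonian}, $dh_\delta$ vanishes on that line field. Lift tangent vectors of $E$ using $\ker\theta$ and $\ker\Omega_{M,\delta}$. The resulting horizontal spaces are orthogonal to the fibres for \eqref{eq:coupling}, and on them the form equals $\omega_E + h_\delta\,d\theta$. This is nondegenerate by Proposition \ref{th:base}(ii).
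\end{proof}

For $2T/3 \leq |t| \leq T$, the bundle and its form agree with the corresponding region of $(Y \times F,\, \omega_Y + \omega_{F,M})$. We can therefore substitute the part $\{|t| \leq T\}$ of the bundle for the neighbourhood of $E \times F$ in $Y \times F$. This yields a closed manifold $X_k$ with symplectic forms $\omega_{k,M,\delta}$. As a manifold, $X_k$ is the blowup of $Y \times F$ along
\begin{equation}
C_k = \{(e,x) \in E \times F \,:\, x \in S_{\tau_k(e)}\} \cong E \times S,
\end{equation}
which has complex codimension $r+1$. In particular, $X_k$ is simply-connected, of real dimension $2(N+15)$. Denote the exceptional divisor by $D$, and the proper transform of $E \times F$ by $D'$. We use the same letters for their Poincar\'e duals. Set
\begin{equation}
\omega_k = \omega_{k,1,r}.
\end{equation}

\begin{proposition} \label{th:deform}
The forms $\omega_k$ are monotone. For each $k$ there is a diffeomorphism $X_0 \to X_k$, the pullback of $\omega_k$ by which is cohomologous and deformation equivalent to $\omega_0$.
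\end{proposition}

\begin{proof}
On $X_k \setminus D$, the forms $\omega_{k,1,\delta}$ are symplectic and cohomologous for all $0 \leq \delta \leq r$. For $\delta = 0$ one gets the restriction of the monotone form on $Y \times F$. So $[\omega_k] - c_1(X_k)$ is a multiple of $D$. A line in an exceptional fibre $\bP^r$ has area $r$, Chern number $r$, and intersection number $-1$ with $D$. Hence the multiple is zero.

By varying $(M,\delta)$, deform $\omega_k$ and $\omega_0$ until Lemma \ref{th:small} applies. Contract the loop $\partial\Delta$ inside $\Delta$ to the point $1/2$. Each loop in this homotopy pulls back the extended family to one over a circle, and the construction above, including Lemma \ref{th:coupling}, applies to that. We obtain a smooth one-parameter family of closed symplectic manifolds, starting at $(X_k,\omega_{k,M,\delta})$ and ending at $(X_0,\omega_{0,M,\delta})$. A smooth trivialization gives the diffeomorphism and the path of forms. The two monotone forms have the same first Chern class, so they are cohomologous.
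\end{proof}

\section{Distinguishing the examples\label{sec:distinguish}}

\subsection{The standard marking}
Let $i: D \to X_k$ be the inclusion. The classes $\gamma_j$ pull back to $D$ along $D \to C_k \to \cS$. Define
\begin{equation} \label{eq:marking}
a_j = i_*\gamma_j, \qquad b = D\,D'\,\sigma, \qquad b' = D\,\xi.
\end{equation}
Since $a_ja_l = i_*(i^*D\;\gamma_j\gamma_l)$, the $a_j$ form a frame.

The divisor $D'$ is a bundle over $E$, whose fibres are the blowups of $F$ along the $S_z$. On it we have the map $[y]: D' \to \bP^{r-1}$. Write $\psi$ for the hyperplane class of the target. Then
\begin{equation} \label{eq:psi}
(\xi - D)|D' = \psi, \qquad D \cap D' = C_k \times \bP^{r-1}.
\end{equation}
Regard each line $L \subset S_z$ as a sphere $L \times \{\mathit{point}\}$ in $D \cap D'$. It maps to a point of $Y$, and $D + D'$ is pulled back from $Y$. Since $\sigma + \xi$ has degree one on $L$, these spheres fall into two homology classes, each containing eight of the lines:
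\begin{equation} \label{eq:classes}
\begin{array}{c|cccc}
& \;\sigma\; & \;\xi\; & \;D\; & \;D'\; \\ \hline
A & 1 & 0 & 0 & 0 \\
A' & 0 & 1 & 1 & -1
\end{array}
\end{equation}
Both have Chern number one, because $c_1(X_k) = c_1(Y) + \sigma + N\xi - rD$. Together with \eqref{eq:marking}, they define a marking $\mathfrak{d}_k$ of $X_k$.

\begin{lemma} \label{th:finite}
Let $X$ be a closed manifold. The images of $(a,b,b')$ under all diffeomorphisms $X_k \cong X$, for all $k$, form a finite set.
\end{lemma}

\begin{proof}
We describe the relevant classes, up to finitely many choices, in terms of the cohomology ring and its integral lattice. As a module over $H^*(Y \times F)$,
\begin{equation} \label{eq:blowup}
H^*(X_k) = H^*(Y \times F) \oplus \bigoplus_{j=0}^{r-1} D^j\, i_*\big(H^*(E) \otimes H^*(S)\big).
\end{equation}
By \eqref{eq:classes}, $\sigma,\xi,D,D'$ are primitive integral classes. So each is determined up to sign by the line it spans. Recall also that a complex projective variety has only finitely many isolated points.

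First, $\sigma^2 = 0$. By \eqref{eq:blowup}, the only degree two classes annihilated by $\sigma$ are its multiples. So $[\sigma]$ is an isolated point of $\{u^2 = 0\} \subset \bP H^2(X_k;\bC)$.

Next, $([D],[\xi])$ belongs to the variety of pairs $([u],[v])$ satisfying $uv^2 = 0$ and $v^{N+1} = 0$, because $\xi^2 = 0$ on $S$. A tangent vector there satisfies
\[
\dot{u}\,\xi^2 + 2D\xi\,\dot{v} = 0, \qquad \xi^N\dot{v} = 0.
\]
The second equation says that $\dot{v} = cD$ modulo $\xi$. In the first equation, $\dot{u}\,\xi^2$ lies in the summand $H^*(Y \times F)$, while $D^2\xi$ is a nonzero element of a different summand. Hence $c = 0$ and $\dot{u}\,\xi^2 = 0$, which forces $\dot{u}$ to be a multiple of $D$. So this point is isolated as well.

By \eqref{eq:psi}, $D'$ annihilates $(\xi-D)^r$. The pushforward of $(\xi - D)^r$ to $Y \times F$ is $\xi^r$, which is not annihilated by any nonzero element of $H^2(Y \times F)$. So $D'$ spans the annihilator of $(\xi-D)^r$ in degree two.

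Finally, consider the kernel of multiplication by $\sigma + \xi$ on $H^4(X_k)$. By \eqref{eq:blowup} and the hard Lefschetz theorem for $F$, it consists of the classes $i_*u$ with $u \in H^2(S)$ orthogonal to $c_1(S)$. We have $(i_*u)^2 = \frac12 (u \cdot u)\, D^2\sigma\xi$, with $D^2\sigma\xi \neq 0$, and the intersection form is negative definite on such $u$. So the kernel contains only finitely many integral classes with square $-2D^2\sigma\xi$. The $a_j$ are among them.
\end{proof}

\subsection{Holomorphic spheres}
The divisor $D'$ is the zero set of $h_r$, and the horizontal spaces from Lemma \ref{th:coupling} are tangent to it. Near $D'$, define an almost complex structure $J$ by taking the complex structure on the fibres $W_z$, and the horizontal lift of an $\omega_E$-tame structure on $E$. This is $\omega_k$-tame near $D'$. Extend it to a tame structure on $X_k$. Then $D'$ is $J$-holomorphic, and so is the projection from a neighbourhood of $D'$ to $E$.

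Choose $s_* \notin \{0,1,2,\infty\}$. Represent $b$ by the submanifold $Q$, and $b'$ by either one of the disjoint submanifolds $Q_0$ and $Q_1$, where
\begin{equation}
Q = D \cap D' \cap \{s = s_*\}, \qquad Q_0 = D \cap \{x_0 = 0\}, \qquad Q_1 = D \cap \{x_1 = 0\}.
\end{equation}
For each line $L$, we have a family of $J$-holomorphic spheres in $D \cap D'$,
\begin{equation} \label{eq:family}
\tau_k^*\,\cU_L \times \bP^{r-1} \longrightarrow E \times \bP^{r-1}.
\end{equation}

\begin{lemma} \label{th:curves}
The $J$-holomorphic spheres in class $A$ which meet $Q$, together with those in class $A'$ which meet both $Q_0$ and $Q_1$, are exactly the members of the sixteen families \eqref{eq:family}. They are regular, and the incidence conditions are transverse.
\end{lemma}

\begin{proof}
By \eqref{eq:classes} and positivity of intersections with a $J$-holomorphic divisor, any such sphere lies in $D'$. Its projection to $E$ has zero area, so the sphere lies in a fibre of $D' \to E$. Within that fibre, it meets $D$ in more points than the intersection number allows, unless it is contained in $D$. So it lies in $S_z \times \bP^{r-1}$. It has degree zero with respect to $\psi$, and degree one with respect to $c_1(S_z)$, so it is of the form $L \times \{\mathit{point}\}$. Conversely, each of those spheres satisfies the relevant incidence conditions in exactly one way.

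The normal bundle of such a sphere in $W_z$ has a filtration whose quotients are $\mathcal{O}(-1)$, coming from $L \subset S_z$; a trivial bundle, coming from $\bP^{r-1}$; and the sum of the normal bundles of $D$ and $D'$. All the degrees are at least $-1$. In the remaining directions, those of $E$, the linearized operator is the standard one on a trivial bundle. This proves regularity.

For $A$, the normal bundles of $D$ and $D'$ are trivial on the sphere, so their sections take arbitrary values at the marked point. Moving that point along the sphere changes $s$ to first order. For $A'$, the normal bundle of $D$ has degree one, so its sections take arbitrary values at the two marked points. Moving those points changes $[x_0:x_1]$ to first order. In both cases, the sections lift to infinitesimal deformations of the sphere, by the bound on the degrees. This proves transversality.
\end{proof}

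By compactness and the implicit function theorem, the constrained moduli spaces only change by a small deformation when we perturb $J$ to a generic structure. The fibrewise linearized operators are complex linear, so the orientations are the natural ones on $E \times \bP^{r-1}$. The incidence conditions are Poincar\'e dual to $\mu(b)$ and $\mu(b')^2$. Hence \eqref{eq:integral} becomes
\begin{equation} \label{eq:localized}
\cI(\zeta) = \sum_L \int_{E \times \bP^{r-1}} \Theta_L\, \mu_L(\zeta),
\end{equation}
where the subscript $L$ refers to the family \eqref{eq:family}.

\begin{proposition} \label{th:compute}
$16k\bZ \subset \Phi(X_k,\omega_k,\mathfrak{d}_k) \subset 8k\bZ$.
\end{proposition}

\begin{proof}
Take a lift $(\hat\gamma,\eta)$ on $\cS$ as in Lemma \ref{th:residue}, and pull it back to a tubular neighbourhood of $D$. Let $\omega_\psi$ be a closed form on $\bP^{r-1}$ representing $\psi$. By \eqref{eq:psi}, we can choose a Thom form $\hat{D}$ of $D$, supported in that neighbourhood, whose restriction to $D \cap D'$ is $\omega_\xi - \omega_\psi$. Then $(\hat{D} \wedge \hat\gamma_j,\, \hat{D}^2 \wedge \eta_i)$ is a lift of $a$.

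Restrict this lift to the total space of \eqref{eq:family}. There, $\omega_\xi$, $\hat\gamma_j$ and $\eta_i$ are pulled back from the three-manifold $\cU_L$, so that $\omega_\xi \wedge \hat\gamma_j$ and $\omega_\xi \wedge \eta_i$ vanish. The restriction is therefore $(-\omega_\psi \wedge \hat\gamma_j,\, \omega_\psi^2 \wedge \eta_i)$. Take a decomposition \eqref{eq:decompose} on $\cU_L$, pull it back, and multiply it by $-\omega_\psi$. This multiplies each of the two factors in the formula \eqref{eq:theta} for $\Theta$ by $\omega_\psi^2$. Hence
\begin{equation}
[\Theta_L] = k\, n_L\, \alpha\,\psi^4.
\end{equation}
By \eqref{eq:localized} and Lemma \ref{th:residue}, for this lift we have $\cI(\zeta) \in 8k\bZ$ for every integral class $\zeta$. This proves the second inclusion.

Since $\alpha$ is primitive, there is an integral class $\alpha^\vee$ on $E$ with $\int_E \alpha\,\alpha^\vee = 1$. Recall that $r \geq 6$, and take
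\begin{equation}
\zeta = -i_*\big(\alpha^\vee\,(\sigma+\xi)\,(\xi-D)^{r-6}\big).
\end{equation}
Its restriction to $D \cap D'$ is $\alpha^\vee(\sigma+\xi)\,\psi^{r-6}(\psi-\xi)$. On $\cU_L$, the class $(\sigma+\xi)\xi$ vanishes, and $\sigma+\xi$ has degree one on the spheres. So $\mu_L(\zeta) = \alpha^\vee\psi^{r-5}$ for every $L$, and
\[
\cI(\zeta) = k\sum_L n_L = 16k.
\]

It remains to show that $\zeta$ is unambiguous. We have $\mu_L(a) = -\gamma(L)\,\psi$. The submanifold $\tau_k^*\,\cU_L \subset C_k$ is Poincar\'e dual to the pullback of $[L] \in H^2(\partial\cS) = H^2(S)$. By Lemma \ref{th:theta} and \eqref{eq:localized}, changing the lift therefore changes $\cI(\zeta)$ by
\[
\sum_i \int_{C_k \times \bP^{r-1}} z_i\, \alpha^\vee\, \psi^{r-3} \Big( \sum_L q_i^*(\gamma(L))\,[L] \Big).
\]
This is zero by Lemma \ref{th:balanced}.
\end{proof}

\subsection{Conclusion}
We can now prove the result stated in the Introduction.

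\begin{corollary}
Each symplectomorphism class contains only finitely many of the $(X_k,\omega_k)$. Consequently, for every $n \geq 22$ there is a closed simply-connected $2n$-manifold with infinitely many monotone symplectic forms which are cohomologous, deformation equivalent, and pairwise not symplectomorphic.
\end{corollary}

\begin{proof}
Fix a closed symplectic manifold $(X,\omega)$, and consider the markings of $X$ obtained from the $\mathfrak{d}_k$ by all symplectomorphisms $(X_k,\omega_k) \cong (X,\omega)$. By Lemma \ref{th:finite}, there are only finitely many possibilities for $(a,b,b')$. For a fixed generic $J$ on $X$, Gromov compactness says that only finitely many classes of area one contain holomorphic spheres. All other classes contribute zero to \eqref{eq:integral}. So these markings give rise to only finitely many groups $\Phi \subset \bR$. By Proposition \ref{th:compute}, each of those groups can arise from at most two values of $k$.

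For the second statement, take $N = n-15$. Use Proposition \ref{th:deform} to transfer all the forms to $X_0$, and keep one from each symplectomorphism class.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{crowley-nordstrom}
D.~Crowley and J.~Nordstr\"om, \emph{The rational homotopy type of $(n-1)$-connected manifolds of dimension up to $5n-3$}, J. Topol. \textbf{13} (2020), 539--575.

\bibitem{dellavedova-gatti}
A.~Della Vedova and A.~Gatti, \emph{Almost K\"ahler geometry of adjoint orbits of semisimple Lie groups}, Math. Z. \textbf{301} (2022).

\bibitem{eliashberg-mishachev}
Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Amer. Math. Soc., 2002.

\bibitem{fine-panov}
J.~Fine and D.~Panov, \emph{Hyperbolic geometry and non-K\"ahler manifolds with trivial canonical bundle}, Geom. Topol. \textbf{14} (2010), 1723--1763.

\bibitem{gromov}
M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

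\bibitem{lerman}
E.~Lerman, \emph{Symplectic cuts}, Math. Res. Lett. \textbf{2} (1995), 247--258.

\bibitem{margulis}
G.~Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991, Chapter IV.

\bibitem{mcduff87}
D.~McDuff, \emph{Examples of symplectic structures}, Invent. Math. \textbf{89} (1987), 13--36.

\bibitem{mcduff-salamon}
D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem{millson}
J.~Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. \textbf{104} (1976), 235--247.

\bibitem{reznikov}
A.~Reznikov, \emph{Symplectic twistor spaces}, Ann. Global Anal. Geom. \textbf{11} (1993), 109--118.

\bibitem{blaier}
N.~Rubin-Blaier, \emph{The quantum Johnson homomorphism and symplectomorphism of 3-folds}, preprint, 2017.

\bibitem{seidel08}
P.~Seidel, \emph{Lectures on four-dimensional Dehn twists}, in: Symplectic 4-manifolds and algebraic surfaces, Lecture Notes in Math. 1938, Springer, 2008, 231--267.

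\bibitem{seidel14}
P.~Seidel, \emph{Abstract analogues of flux as symplectic invariants}, M\'em. Soc. Math. Fr. \textbf{137} (2014); arXiv:1108.0394.

\bibitem{smith-ward}
I.~Smith and A.~Ward, \emph{Mapping-space Gromov--Witten classes and the Fano variety of lines}, arXiv:2611.05324.

\end{thebibliography}

\end{document}
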